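# Derivation of the incompressible Vlasov–Euler equations from the Navier–Stokes equations with freely moving spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N=\varepsilon^{-3}$ rigid spheres that move according to Newton's laws in a Navier–Stokes fluid in $\mathbb R^3$ with no-slip conditions. The viscosity is $\varepsilon^\gamma$, the radius has the critical order $\varepsilon^{3-\gamma}$, and the total particle mass is of order one. For $0<\gamma<1/10$ we prove that every smooth solution of the incompressible Vlasov–Euler equations is a limit of this system on its whole interval of existence. We construct initial configurations from which no Leray solution develops a collision, the fluid velocity converges at the rate $\varepsilon^\gamma$, and every single particle follows a characteristic of the limit equation. The microscopic dynamics is deterministic and is not regularized.

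## 1 Introduction

A thin spray at large Reynolds number is commonly modelled by the Euler equations for the gas, coupled to a Vlasov equation for the droplets through a linear drag force [BD06, CDM11]. The drag is Stokes' law, so the model treats the gas as viscous at the scale of a droplet and as ideal at the scale of the cloud. Its justification must therefore combine a mean-field limit with a vanishing viscosity limit in the presence of many no-slip boundaries.

For particles that are held fixed, Höfer [Hö23] identified the scaling in which the drag survives the inviscid limit, and derived the Euler–Brinkman equations. He proposed this as a first step towards the justification of Vlasov–Euler models. In the present paper the particles move freely, and we derive the coupled system on a part of his critical line, for suitably prepared initial configurations.

### 1.1 Setting and outline of the main results

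The fluid has density one and viscosity $\nu$. The particles are homogeneous closed balls $B_j(t)$ with centres $X_j(t)$, radius $a$ and mass $M=m+\frac43\pi a^3$. With $\Sigma=\nu(\nabla u_N+\nabla u_N^T)-p_N\mathrm{Id}$ and $n$ the normal pointing into the fluid, the equations are

$$
\begin{gathered}
\partial_tu_N+u_N\cdot\nabla u_N-\nu\Delta u_N+\nabla p_N=0,\quad \operatorname{div}u_N=0\quad\text{in }\mathbb R^3\setminus\textstyle\bigcup_jB_j(t),\\
u_N=V_j+\omega_j\times(x-X_j)\quad\text{on }B_j(t),\\
\dot X_j=V_j,\qquad M\dot V_j=\int_{\partial B_j}\Sigma n,\qquad \tfrac25Ma^2\dot\omega_j=\int_{\partial B_j}(x-X_j)\times\Sigma n .
\end{gathered}\tag{1.1}
$$

We write $Z_j=(X_j,V_j)$ and impose the scaling

$$
N=\varepsilon^{-3},\qquad \nu=\varepsilon^\gamma,\qquad 6\pi\nu a=m=\frac1N.\tag{1.2}
$$

Thus $a\sim\varepsilon^\alpha$ with $\alpha+\gamma=3$, which is the critical regime of [Hö23]. The relaxation time of a particle is one.

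A *Leray solution* consists of Lipschitz curves $X_j$ with $|X_j-X_k|\ge2a$ for $j\ne k$, and a divergence free field $u_N\in C_w([0,T];L^2(\mathbb R^3))\cap L^2(0,T;H^1(\mathbb R^3))$ that satisfies the second line of (1.1) with $V_j=\dot X_j$. It obeys the energy inequality

$$
\mathcal E_N(t)+\nu\int_0^t\|\nabla u_N\|_{L^2}^2\le\mathcal E_N(0),\qquad
\mathcal E_N=\tfrac12\|u_N\|_{L^2}^2+\tfrac m2\sum_j\big(|V_j|^2+\tfrac25a^2|\omega_j|^2\big),\tag{1.3}
$$

and the momentum balance against divergence free test functions that are rigid near the balls. We only need test functions $\phi$ that equal a constant $\phi_j(t)$ on $B_j(t)$. For these the balance reads

$$
\Big[\int u_N\cdot\phi+m\sum_jV_j\cdot\phi_j\Big]_0^t=\int_0^t\Big\{\int\big(u_N\cdot\partial_t\phi+u_N\otimes u_N:\nabla\phi-\nu\nabla u_N:\nabla\phi\big)+m\sum_jV_j\cdot\dot\phi_j\Big\}.\tag{1.4}
$$

We refer to [DE99, Fei03] for the existence theory and to [FRZ23, Section 2.1] for the formulation in general domains. Before the first contact, weak continuity in time is only a choice of representative. It makes the velocities $V_j$ continuous.

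If each particle obeys Stokes' law, one is led to

$$
\begin{gathered}
\partial_tf+v\cdot\nabla_xf+\operatorname{div}_v((u-v)f)=0,\\
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=F:=\int(v-u)f\,dv,\qquad\operatorname{div}u=0.
\end{gathered}\tag{1.5}
$$

For $\nu=0$ these are the *incompressible Vlasov–Euler equations*. We call a solution $(u^{\rm E},f^{\rm E})$ of them *smooth* on $[0,T]$ if $u^{\rm E}\in C([0,T];H^s)$ for all $s$ and $f^{\rm E}$ is a smooth, compactly supported probability density. Its initial value is denoted by $(u_{\rm in},f_{\rm in})$, and the flow of $(v,u^{\rm E}-v)$ by $\Phi^{\rm E}_t$. Smooth data produce such a solution at least for a short time.

### 1.2 Statement of the main results

**Theorem 1.1 (Vlasov–Euler limit).** *Let $0<\gamma<1/10$, assume (1.2), and let $(u^{\rm E},f^{\rm E})$ be a smooth solution of the Vlasov–Euler equations on $[0,T]$. There is a constant $C$, and for all large $N$ there are points $z_1,\dots,z_N\in\mathbb R^6$, with the following property. Every Leray solution of (1.1) on $[0,T]$ with*

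$$
\|u_N(0)-u_{\rm in}\|_{L^2}+\max_j\big(|Z_j(0)-z_j|+a|\omega_j(0)|\big)\le N^{-7/12}\tag{1.6}
$$

*satisfies, for all $t\le T$,*

$$
\min_{j\ne k}|X_j(t)-X_k(t)|\ge\frac{N^{-1/2}}{2\log N}\gg a\tag{1.7}
$$

*and, with $\mathcal W_1$ the Wasserstein distance,*

$$
\|u_N(t)-u^{\rm E}(t)\|_{L^2}+\max_j|Z_j(t)-\Phi^{\rm E}_t(z_j)|+\mathcal W_1\Big(\frac1N\sum_j\delta_{Z_j(t)},f^{\rm E}(t)\Big)\le C\varepsilon^\gamma.\tag{1.8}
$$

The error in (1.8) comes from the viscous term in (1.5). The errors caused by the individual particles are much smaller.

**Theorem 1.2 (Estimates below the scale $N^{-1/2}$).** *In the situation of Theorem 1.1, let $(u,f)$ be the solution of (1.5) with viscosity $\nu$ and data $(u_{\rm in},f_{\rm in})$, given by Lemma 2.1, and let $\Phi_t$ be its flow. Then, for all $t\le T$,*

$$
\|u_N(t)-u(t)\|_{L^2}\le C(\log N)^CN^{-7/12}\nu^{-3/2},\qquad
\max_j|Z_j(t)-\Phi_t(z_j)|\le C(\log N)^CN^{-8/15}\nu^{-1}.
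$$

*Both bounds are $o(N^{-1/2})$.*

**Remark 1.3.**

- There is no restriction on $T$, on the size of the data, or on the velocity distribution. The proof applies equally to a solution that is only given on a shorter interval, so the life span of (1.1) is not limited by contacts before time $T$.
- The points $z_j$ form a stratified random sample of $f_{\rm in}$, in which each point is then displaced by at most $N^{-1/2}$. The construction depends on the limit solution and succeeds with probability tending to one.
- The initial velocity need not contain the Stokes layers around the particles. Making $u_{\rm in}$ constant on the balls with the operator (2.6) changes it by $O((Na^3)^{1/2})\ll N^{-7/12}$ in $L^2$, which gives data satisfying (1.6).

### 1.3 Previous results

For fixed obstacles and fixed viscosity, the Brinkman force was derived in [All90, DGR08, FNN16], among many other works. With vanishing viscosity, the Euler equations were obtained around one small obstacle in [ILN09] and in planar perforated domains in [LM16]. The critical regime is due to [Hö23]. Höfer and Hübner-Rosenau extended it to random configurations [HH26a] and to measure-valued limits [HH26b]. In all these works the particle motion is prescribed.

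For freely moving bodies in a Navier–Stokes fluid, [FRZ23, BFRZ26] give conditions under which a cloud has no effect on the fluid, and [BFRZ24] obtains a Brinkman term for very heavy particles. A single small body with vanishing viscosity is studied in [You26].

The closest results with a kinetic limit concern the stationary Stokes equations at fixed viscosity. Höfer and Schubert [HS23b] derive the Vlasov–Stokes equation perturbatively, for vanishing particle inertia. Höfer, Mecherbet and Schubert [HMS25] allow inertia of order one, for monokinetic data and short times.

Viscous spray models have also been obtained from point particles with noise and a postulated, mollified drag [FLR21, GOPR26], and from Boltzmann mixtures [BDGR17, LX26]. We know of no earlier derivation of (1.5) with $\nu=0$ from (1.1).

### 1.4 Elements of the proof

As in [Hö23], we estimate the relative energy between $u_N$ and a smooth field that is corrected by truncated Stokes solutions, and we control the convective term by Hardy's inequality. Three further problems arise when the particles move.

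*Loss of a derivative.* If the particles are displaced by $\xi_j$ from their characteristics, the relative energy contains a term of size $\frac1N\sum_j|\xi_j||\nabla e(X_j)|$, where $e$ is the error in the fluid velocity. Absorbing it in the dissipation produces a Gronwall factor $e^{Ct/\nu}$, which restricts the viscosity to $\nu\gtrsim1/\log N$. Instead, we show that $\xi_j$ is, up to a small remainder, the linear response of the characteristics to a local average of $e$. The dangerous derivative then becomes a derivative in the velocity variable, and we move it onto $f$. This is a particle version of the usual $L^2$ estimate for the linearized Vlasov equation, and it makes the Gronwall constant independent of $\nu$.

*Collisions.* Generic characteristics pass each other at distances of order $N^{-1/2}$ or less. We therefore need more accuracy than independent sampling provides. Stratified sampling, a classical device in discrepancy theory [BC87], lowers the fluctuations of the fluid velocity to $N^{-7/12}/\nu$. Small displacements of mean zero then separate all characteristics without spoiling this bound.

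*Control of each particle.* The energy only controls averages over the particles. We obtain a drag law for each of them by testing (1.4) with a truncated Stokes solution that follows it. For stationary Stokes flow, a related formula appears in [HS23a, Lemma 5.1]. Our test functions overlap many other particles, where we make them constant, in the spirit of the restriction operator of [FRZ23]. The argument is closed by a continuity argument for the largest deviation from the characteristics, as in mean-field limits with singular forces [HJ15, LP17].

### 1.5 Some possible generalizations and open problems

We do not cover the whole critical line. The particle Reynolds number $a/\nu$ and the collision frequency $Na^2$ are both of order $\varepsilon^{3-2\gamma}$, so we expect the same limit for all $\gamma<3/2$. Our restriction is the condition $N^{-7/12}\nu^{-5/2}\ll N^{-1/2}$, and the powers of $\nu$ in it are probably not optimal.

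We also do not treat independent initial data. Heuristically, about $N^2a^2\sim\nu^{-2}$ pairs then collide, and one would have to follow the solution through these events. A derivation of the Fokker–Planck term in [CDM11] from randomly forced particles would be of interest as well.

### 1.6 Outline of the rest of the paper

Section 2 collects the notation and some tools. The points $z_j$ are constructed in Section 3, and the corrector is estimated in Section 4. Section 5 contains the proofs of the theorems.

## 2 Preliminaries

### 2.1 Notation

Constants $C$, and those implicit in $\lesssim$, depend only on $\gamma$, $T$ and $(u^{\rm E},f^{\rm E})$. The letter $L$ stands for a quantity $C(\log N)^C$ and may change from line to line. We take $N$ large, write $\|\cdot\|$ for the norm of $L^2(\mathbb R^3)$, and set

$$
\lambda=N^{-1/30},\quad \ell_2=\lambda,\quad \ell_1=\lambda^4,\quad h=\lambda^5=N^{-1/6},\quad r_0=\lambda^{10}=N^{-1/3},
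$$

$$
d=\frac{\lambda^{15}}{\log N}=\frac{N^{-1/2}}{\log N},\qquad \delta=\frac{\lambda^{35/2}}\nu=\frac{N^{-7/12}}\nu,\qquad\theta=\frac\lambda\nu .
$$

Since $\gamma<1/10$, the number $\theta$ is a negative power of $N$. In particular $\lambda\le\nu$ and $L\theta\to0$. From $Na=1/(6\pi\nu)$ we get

$$
Nar_0^2=N^{1/3}a\le\lambda^{5/2}\delta,\qquad N^{5/12}a\le\delta,\qquad \nu^{-1}\big(a+(Na^3)^{1/2}+d\ell_1\big)\lesssim\delta.\tag{2.1}
$$

### 2.2 The viscous kinetic system

**Lemma 2.1.** *For small $\nu$, system (1.5) has a solution $(u,f)$ on $[0,T]$ with data $(u_{\rm in},f_{\rm in})$. The support of $f$ lies in a ball independent of $\nu$, and*

$$
\sup_{t\le T}\big(\|u-u^{\rm E}\|_{H^{10}(\mathbb R^3)}+\|f-f^{\rm E}\|_{H^{10}(\mathbb R^6)}\big)\lesssim\nu .
$$

*Proof.* This is the classical energy method [MB02, Chapter 3]; see [BD06] for sprays. The differences $U=u-u^{\rm E}$ and $g=f-f^{\rm E}$ solve

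$$
\begin{gathered}
\partial_tU+u\cdot\nabla U-\nu\Delta U+\nabla q=\nu\Delta u^{\rm E}-U\cdot\nabla u^{\rm E}+\int\big((v-u)g-Uf^{\rm E}\big)dv,\\
\partial_tg+v\cdot\nabla_xg+\operatorname{div}_v((u-v)g)=-U\cdot\nabla_vf^{\rm E}.
\end{gathered}
$$

No derivative of $U$ or $g$ occurs on the right. Let $y^2=\|U\|_{H^{10}}^2+\|g\|_{H^{10}}^2$. While $y\le1$, the field $u$ is bounded, so the support of $f$ stays in a fixed ball. Leibniz' rule and Sobolev's embedding in $x$ then give $y'\lesssim y+\nu$. The same estimates yield a local solution by iteration, and Gronwall's inequality continues it to $[0,T]$ with $y\lesssim\nu$. ∎

From now on $(u,f)$ is this solution. By the equations, $u$ is bounded in $C^3_{t,x}$, $\partial_tu$ in $C^2_{t,x}$, and $f$ and $F$ in $C^1$, uniformly in $\nu$. Let $\Phi_{t,s}$ be the flow of $(v,u-v)$ from time $s$ to time $t$, and $\mathsf X_{t,s}$ its position component. We omit $s$ when $s=0$. The flow is uniformly bi-Lipschitz, bounded in $C^3$ on bounded sets, and has Jacobian $e^{-3(t-s)}$.

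Fix a cube $\mathcal Z\subset\mathbb R^6$ containing $\operatorname{supp}f_{\rm in}$, and let $\mathcal Z'$ be its $1$-neighbourhood. Then

$$
\big|\{z\in\mathcal Z':|\mathsf X_t(z)-x|\le r\}\big|\lesssim r^3\qquad\text{for all }t,x,r.\tag{2.2}
$$

**Lemma 2.2.** *For $z\ne z'$ and $s>0$, the set $\{t\le T:|\mathsf X_t(z)-\mathsf X_t(z')|\le s\}$ is covered by $C$ intervals of length $Cs/|z-z'|$.*

*Proof.* Let $y(t)=\mathsf X_t(z)-\mathsf X_t(z')$ and $w=|z-z'|$. Then $|y|+|\dot y|\ge cw$ and $|\ddot y|\le Cw$. We may assume $s\le cw/2$. If $|y(t_0)|\le s$, then $|\dot y(t_0)|\ge cw/2$, so $|y(t)-y(t_0)|\ge cw|t-t_0|/4$ for $|t-t_0|\le\tau:=c/(2C)$. Hence the set has diameter at most $8s/(cw)$ within each interval of length $\tau$. ∎

### 2.3 Truncated Stokes solutions

Let $\vartheta$ be a smooth radial cut-off, equal to $1$ on $\{|x|\le1\}$ and supported in $\{|x|\le2\}$. Put

$$
\psi(x)=\begin{cases}\frac14(3a^2+|x|^2),&|x|\le a,\\ \frac14(3a|x|+a^3|x|^{-1}),&|x|\ge a.\end{cases}
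$$

Then $\psi\in C^{2,1}_{\rm loc}$ and $\Delta^2\psi=-6\pi a\,\sigma$, where $\sigma$ is the uniform probability measure on $\{|x|=a\}$. For $\ell\in\{\ell_1,\ell_2,1\}$ let $\psi^\ell=\vartheta(2\cdot/\ell)\psi$, and define $S^\ell$ and $\chi^\ell$ by

$$
S^\ell=(\mathrm{Id}\,\Delta-\nabla^2)\psi^\ell,\qquad\Delta^2\psi^\ell=-6\pi a(\sigma-\chi^\ell).
$$

The matrix $S^\ell$ is symmetric, even and Lipschitz, and its columns are divergence free. It equals $\mathrm{Id}$ for $|x|\le a$ and vanishes for $|x|\ge\ell$. For $a\le|x|\le\ell/2$ it is the Stokes flow around a translating sphere. The function $\chi^\ell$ is smooth, radial and supported in $\{\ell/2\le|x|\le\ell\}$. Moreover,

$$
|\nabla^kS^\ell|\lesssim_k a|x|^{-1-k}\ \ (|x|>a),\qquad|\nabla^k\chi^\ell|\lesssim_k\ell^{-3-k}.\tag{2.3}
$$

For $b\in\mathbb R^3$, the field $-\Delta S^\ell b$ equals $-\Delta^2\psi^\ell\, b$ up to a gradient. So for every divergence free $g\in H^1$,

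$$
\nu\int\nabla\big(S^\ell(\cdot-y)b\big):\nabla g=m\,b\cdot(\sigma*g-\chi^\ell*g)(y).\tag{2.4}
$$

By Hölder's and Sobolev's inequalities,

$$
\|\nabla^k\chi^\ell*g\|_{L^\infty}\lesssim_k\ell^{-1/2-k}\|\nabla g\|,\qquad\|\chi^\ell*g\|\lesssim\|g\|.\tag{2.5}
$$

If $g$ is divergence free on $\{|x-y|\le2a\}$, it is the curl of $\Pi(x)=\int_0^1g(y+s(x-y))\times s(x-y)\,ds$. We set

$$
\mathcal B_yg=\operatorname{curl}\big(\vartheta((\cdot-y)/a)\,\Pi\big).\tag{2.6}
$$

This field is divergence free, equals $g$ for $|x-y|\le a$, and vanishes for $|x-y|\ge2a$. With suprema over $\{|x-y|\le 2a\}$, and for time dependent $y$ and $g$,

$$
|\mathcal B_yg|\lesssim\sup|g|,\quad|\nabla\mathcal B_yg|\lesssim a^{-1}\sup|g|+\sup|\nabla g|,\quad(\partial_t+\dot y\cdot\nabla)\mathcal B_yg=\mathcal B_y(\partial_t+\dot y\cdot\nabla)g.\tag{2.7}
$$

On time intervals without contact, (1.4) extends to all divergence free $\phi\in W^{1,\infty}_{t,x}\cap H^1_{t,x}$ that are constant on the balls. Indeed, at distance $\tau$ from $B_j$ the potential $\Pi$ of $\phi-\phi_j$ is $O(\tau^2)$ and its first derivatives are $O(\tau)$. Subtracting the curl of $\Pi$ times a cut-off of width $\tau$ makes $\phi$ constant near $B_j$. This correction is bounded in $W^{1,\infty}$ and its support has vanishing measure as $\tau\to0$. It remains to mollify and to truncate at infinity.

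## 3 Construction of the initial configurations

Let $A(t,x,v)=v-u(t,x)$ and $A'=(\partial_t+v\cdot\nabla_x+(u-v)\cdot\nabla_v)A$. We denote by $\mathscr A$ the set of components of $A$, $A\otimes v$ and $A'$. We denote by $\mathscr K$ the set of components of

$$
a^{-1}(1-\vartheta(\cdot/r_0))S^\ell\quad(\ell=\ell_1,\ell_2,1),\qquad a^{-1}\ell_1\nabla(S^1-S^{\ell_1}),\qquad\chi^1 .
$$

Each $K\in\mathscr K$ is supported in $\{r_0\le|x|\le1\}$ and satisfies $|\nabla^kK|\lesssim|x|^{-1-k}$ for $k\le2$.

Given points $z_j$, we write $\bar Z_j=(\bar X_j,\bar V_j)=\Phi_t(z_j)$ and $\bar X_{ij}=\bar X_i-\bar X_j$. We introduce the measures on $\mathbb R^3$

$$
\mathcal M_\varphi(t)=m\sum_j\varphi(t,\bar Z_j)\delta_{\bar X_j}-\int\varphi f\,dv .
$$

With $\tilde g=\chi^{\ell_1}*g$, we also define bilinear forms on $\dot H^1(\mathbb R^3;\mathbb R^3)$ by

$$
Q_{t,s}(z)[g,g']=A(t,\Phi_tz)\cdot\nabla\tilde g(\mathsf X_tz)\,\nabla_v\mathsf X_{t,s}(\Phi_sz)\,\tilde g'(\mathsf X_sz),\qquad0\le s\le t\le T,
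$$

where gradients are Jacobian matrices. Let $q(t,s)$ be the norm of the form $m\sum_jQ_{t,s}(z_j)-\int Q_{t,s}f_{\rm in}$.

**Proposition 3.1.** *For large $N$ there are $z_1,\dots,z_N\in\mathcal Z'$ such that, for all $t\le T$, $x\in\mathbb R^3$ and all $i$:*

- **(C1)** $|\bar X_{ij}(t)|\ge d$ *for $j\ne i$.*
- **(C2)** $\#\{j:|\bar X_j(t)-x|\le r\}\le LNr^3$ *for $r\ge r_0$.*
- **(C3)** $\int_0^T\sum_{j\ne i}|\bar X_{ij}|^{-2}\mathbf 1_{|\bar X_{ij}|\le r_0}\,dt\le LN^{5/6}$.
- **(C4)** $|K*\mathcal M_\varphi(t)|\le LN^{-7/12}$ *for $K\in\mathscr K$ and $\varphi\in\mathscr A$.*
- **(C5)** $\|q\|_{L^2(\{0\le s\le t\le T\})}\lesssim\lambda^3$.
- **(C6)** $\mathcal W_1(m\sum_j\delta_{z_j},f_{\rm in})\lesssim h$.

*Proof.* *Step 1: A stratified sample.* Divide $\mathcal Z$ dyadically, down to cubes of side comparable to $h$. From the restriction of $f_{\rm in}$ to each finest cube, split off as many measures of mass $1/N$ as possible. There are at most $C$ of them, since $Nh^6=1$. Pass the remainder, of mass less than $1/N$, to the parent cube. There, add the $64$ remainders and repeat. Nothing is left at the top, because the total mass is one.

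We obtain $f_{\rm in}=m\sum_j\pi_j$, where each probability measure $\pi_j$ is assigned to a dyadic cube that contains its support. Each cube is used at most $C$ times. Let $Y_j$ be independent with laws $\pi_j$. The average side length of the $N$ cubes is $\lesssim m\sum_ss^{-5}\lesssim h$, the sum being over dyadic $s\gtrsim h$. Hence (C6) holds for the $Y_j$.

*Step 2: Properties of the sample.* Put $\rho=N^{-1/2}$ and $y_{ij}(t)=|\mathsf X_t(Y_i)-\mathsf X_t(Y_j)|$. We claim that, with probability tending to one:

- (a) $|Y_i-Y_j|\ge r_0/\log N$ for all $i\ne j$.
- (b) For all $i$ and $s\in[\rho,1]$, at most $C(Ns^2+\log N)$ indices $j$ satisfy $\min_ty_{ij}\le s$.
- (c) For all $i$ and $s\in[\rho,1]$, we have $\int_0^T\#\{j\ne i:y_{ij}\le s\}\,dt\le L(Ns^3+s/r_0)$.
- (d) (C2), (C4) and (C5) hold with $Y_j$ in place of $z_j$.

We use that $\sum_j\mathbb P(Y_j\in G)=N\int_Gf_{\rm in}$ for every set $G$. We also use Chernoff's bound: a sum of independent variables with values in $[0,b]$ exceeds twice its mean by more than $Cb\log N$ with probability at most $N^{-100}$. It suffices to treat dyadic $s$ and $r$, and $(t,x)$ in a net of polynomial size in a bounded set.

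The probability that (a) fails is $\lesssim N^2(r_0/\log N)^6\to0$. Property (C2) follows from (2.2) and Chernoff's bound.

For (b), condition on $Y_i$ and apply (2.2) on a time grid of mesh $s$. The set of $z\in\mathcal Z$ whose trajectory comes within $s$ of that of $Y_i$ has measure $\lesssim s^2$, and Chernoff's bound applies.

For (c), condition on $Y_i$ and consider the variables $|\{t:y_{ij}\le s\}|\,\mathbf 1_{|Y_i-Y_j|\ge r_0/\log N}$. Their total mean is $\lesssim Ns^3$ by (2.2), and each is at most $Ls/r_0$ by Lemma 2.2.

For (C4), split $K$ smoothly into $O(\log N)$ pieces $K_r$ supported where $|x|\sim r$. The function $g(z)=K_r(x-\mathsf X_tz)\varphi(t,\Phi_tz)$ satisfies $|g|\lesssim r^{-1}$ and $|\nabla g|\lesssim r^{-2}$. By (2.2), $\sum_j\operatorname{Var}g(Y_j)\lesssim Nr$. For $r\ge h$ stratification gives more, again by (2.2):

- At most $Cr^3s^{-6}$ cubes of side $s\le r$ meet the support of $g$. Each contributes a variance $\lesssim s^2r^{-4}$.
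- At most $Cs^{-3}$ cubes of side $s>r$ meet it. Each contributes a variance $\lesssim r^{-2}$.

Summing over dyadic $s\gtrsim h$ gives $r^{-1}h^{-4}+r^{-5}\lesssim Nh$. So the total variance is $\lesssim Nh$ for every $r$. Bernstein's inequality bounds the deviation of $m\sum_jg(Y_j)$ from $\int gf_{\rm in}$ by $Lm(\sqrt{Nh}+r_0^{-1})\le LN^{-7/12}$, except with probability $N^{-100}$.

For (C5), note that $Q_{t,s}(z)$ is a sum of boundedly many products of two linear functionals. By (2.5), its Hilbert–Schmidt norm is $\lesssim\ell_1^{-2}$, and its Lipschitz constant in $z$ is $\lesssim\ell_1^{-3}$. Independence gives $\mathbb E\,q(t,s)^2\lesssim N^{-1}\ell_1^{-4}=\lambda^{14}$, and Markov's inequality applies.

*Step 3: Separating the trajectories.* Fix a sample satisfying (a)–(d). We choose $z_j=Y_j+\beta_j$ successively, with $\beta_j$ uniformly distributed in

$$
\mathcal F_j=\big\{\beta\in\mathbb R^6:\ |\beta|\le\rho,\ \ |\mathsf X_t(Y_j\pm\beta)-\mathsf X_t(z_k)|\ge d\ \text{ for both signs, all }t\le T\text{ and all }k<j\big\}.
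$$

We have to show that this set has positive measure. Suppose that $|\mathsf X_t(Y_j+\beta)-\mathsf X_t(z_k)|<d$ for some $t$ and $k<j$. Let $w=|Y_j-Y_k|$, so that $w\gg\rho$ by (a). The two trajectories have relative speed $\lesssim w$. Their distance is therefore $\lesssim d$ at some point $t'$ of a time grid of mesh $d/w$, and then $y_{jk}(t')\lesssim\rho$.

By (b), this is possible for only $C\log N$ indices $k$. By Lemma 2.2, it is possible for only $C\rho/d$ grid points for each such $k$. Since $\Phi_{t'}$ is bi-Lipschitz, each pair $(k,t')$ excludes a set of $\beta$ of volume $\lesssim d^3\rho^3$. The excluded fraction of the ball is thus $\lesssim(d/\rho)^2\log N=1/\log N$. The construction is well defined, and (C1) holds.

*Step 4: The remaining properties.* The trajectories have moved by $O(\rho)$, so (C2) and (C6) persist. The function $q$ changes by $\lesssim\rho\ell_1^{-3}=\lambda^3$, which gives (C5).

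For $d\le s\le r_0$, property (c) at radius $s+C\rho\le Ls$ yields $\int_0^T\#\{j\ne i:|\bar X_{ij}|\le s\}\,dt\le Ls/r_0$. Summing dyadically bounds the integral in (C3) by $L/(r_0d)\le LN^{5/6}$.

For (C4), let $g(z)=K(x-\mathsf X_tz)\varphi(t,\Phi_tz)$ and expand $m\sum_j(g(z_j)-g(Y_j))$ to second order. By (C2), the remainder is at most $L\rho^2$, and $\sum_j|\nabla g(Y_j)|^2\le LN/r_0$. The sets $\mathcal F_j$ are symmetric, so the linear term $m\sum_j\beta_j\cdot\nabla g(Y_j)$ is a martingale. By Azuma's inequality it is at most $Lm\rho(N/r_0)^{1/2}=LN^{-5/6}$, except with probability $N^{-100}$. A union bound over the net finishes the proof. ∎

## 4 Corrector estimates

Fix points as in Proposition 3.1 and a Leray solution satisfying (1.6). We write

$$
\zeta_j=(\xi_j,\eta_j)=Z_j-\bar Z_j,\qquad A_j=A(t,\bar Z_j)=-\dot{\bar V}_j,\qquad X_{ij}=X_i-X_j .
$$

Throughout this section we work on an interval $[0,T_*]$ on which

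$$
\max_j|\zeta_j|\le d/4.\tag{4.1}
$$

Then the $Z_j$ are bounded and $\frac12|\bar X_{ij}|\le|X_{ij}|\le\frac32|\bar X_{ij}|$. In particular, the balls of radius $2a$ around the $X_j$ are disjoint. Property (C2) also holds for the $X_j$. Dyadic summation, (C1) and (C3) give, for $h\le\ell\lesssim1$ and $p=1,2$,

$$
\sum_{r_0/2\le|x-X_j|\le2\ell}|x-X_j|^{-p}\le LN\ell^{3-p},\qquad
\sum_{j\ne i}\frac a{|X_{ij}|^{2}}\le\frac L\nu,\qquad
\int_0^{T_*}\sum_{0<|X_{ij}|\le2\ell}|X_{ij}|^{-2}\le LN\ell.\tag{4.2}
$$

The effect of the nearest particles is measured by

$$
P(t,x)=\sum_j\frac{a\,\mathbf 1_{|x-X_j|\le2r_0}}{a+|x-X_j|},\qquad P_i(t)=\sum_{j\ne i}\frac{a\,\mathbf 1_{|X_{ij}|\le3r_0}}{|X_{ij}|}.
$$

Each sum has at most $L$ nonzero terms. Therefore $P_i\le La/d$, $P\lesssim1$ and $\|P\|_{L^3}^3\le LNa^3$. By (C2), the mean of $P$ over a ball of radius $\ell\ge r_0$ is at most $LNar_0^2$. Using (C3) and (2.1), we arrive at

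$$
\|P\|_{L^3}\le L\lambda^{5/2}\delta,\qquad|\chi^\ell|*P\le L\delta,\qquad\|P_i\|_{L^2(0,T_*)}\le L\delta.\tag{4.3}
$$

For $\varphi\in\mathscr A$ and $\ell\in\{\ell_1,\ell_2\}$ we define

$$
W^\ell_\varphi=\sum_jS^\ell(\cdot-X_j)\varphi(t,\bar Z_j)-NS^\ell*\int\varphi f\,dv,\qquad
\overline W_\varphi=N(S^1-S^{\ell_1})*\mathcal M_\varphi .
$$

We use the same notation for vector and matrix valued $\varphi$, with $S^\ell$ acting on the first index. The near field $W^\ell_\varphi$ is centred at the true positions, and the far field $\overline W_\varphi$ at the characteristics.

**Lemma 4.1.** *We have*

$$
|W^\ell_\varphi|\le L(\delta+d\ell/\nu+P),\qquad|\overline W_\varphi|+\ell_1|\nabla\overline W_\varphi|\le L\delta .
$$

*If $|x-X_i|\le2a$ and the term $j=i$ is omitted from $W^\ell_\varphi(x)$, the first bound holds with $P_i$ in place of $P$.*

*Proof.* Split $S^\ell$ with the cut-off $\vartheta(\cdot/r_0)$. For the inner part, the sum is $\lesssim P$, or $\lesssim P_i$ if the term $i$ is omitted, and the convolution is $\lesssim Nar_0^2\le\delta$. For the outer part, replacing $X_j$ by $\bar X_j$ costs $LdNa\ell$ by (2.3) and (4.2). What remains is at most $LNaN^{-7/12}\le L\delta$ by (C4). The bound on $\overline W_\varphi$ is also (C4), since $S^1-S^{\ell_1}$ is a difference of two outer parts. ∎

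Let $W_\varphi=W_\varphi^{\ell_1}+\overline W_\varphi$ and $W=W_A$. Our comparison field is

$$
\check u=u+W-\sum_jR_j,\qquad R_j=\mathcal B_{X_j}g_j,\qquad g_j=u+W-S^{\ell_1}(\cdot-X_j)A_j-u(t,\bar X_j).
$$

It is divergence free and Lipschitz, and on $B_j$ it equals $A_j+u(t,\bar X_j)=\bar V_j$. So it is admissible in (1.4). The corrector $\check w=\check u-u$ is supported in a fixed ball.

**Lemma 4.2.** *On $[0,T_*]$ the following holds.*

*(i) $|\check w|\le L(\delta+P)$ and $|\nabla\check w|\lesssim1/a$. Moreover,*

$$
\|\check w\|+\|\check u\otimes\check u-u\otimes u\|+\|\partial_t\check w\|_{H^{-1}}\le L\delta .
$$

*(ii) For all $g\in H^1$, we have $\int|g|^2|\nabla\check u|\le C\|g\|^2+\frac\nu8\|\nabla g\|^2$.*

*(iii) For all divergence free $g\in H^1$,*

$$
\nu\int\nabla\check w:\nabla g=m\sum_jA_j\cdot(\sigma*g)(X_j)-\int F\cdot g-D[g]+\mathcal R[g],
$$

*where, with $\tilde g=\chi^{\ell_1}*g$,*

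$$
D[g]=m\sum_jA_j\cdot\big(\tilde g(X_j)-\tilde g(\bar X_j)\big),
$$

$$
|\mathcal R[g]|\le L\delta\|g\|+\frac\nu8\|\nabla g\|^2+Cm\sum_j|\xi_j|^2+Lm\sum_j(\delta^2+P_j^2).
$$

*Proof.* *Step 1: The local corrections.* For $|x-X_j|\le2a$, Lemma 4.1 and (2.1) give $|g_j|\le C|\xi_j|+L(\delta+P_j)$. Estimating each term separately by (2.3), (C2) and (4.2), we get $|\nabla g_j|+|\partial_tg_j|\le L/\nu$. Thus (2.7) and (2.1) yield

$$
|R_j|+a|\nabla R_j|\le C|\xi_j|+L(\delta+P_j)\le1,\qquad|(\partial_t+V_j\cdot\nabla)R_j|\le L/\nu.\tag{4.4}
$$

*Step 2: Proof of (i).* We have $P\ge1/3$ on the support of $R_j$. So the bound on $\check w$ follows from Lemma 4.1, and the bound on $\nabla\check w$ from (2.3), (4.2) and (4.4). The first two $L^2$ bounds follow from (4.3) and $|\check u|\le L$. By the Vlasov equation,

$$
\partial_tW=W_{A'}-\operatorname{div}W_{A\otimes v}-\operatorname{div}\sum_jS^{\ell_1}(\cdot-X_j)A_j\otimes\eta_j .
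$$

The last sum is at most $Ld(\ell_1^2/\nu+P)$. Hence $\|\partial_tW\|_{H^{-1}}\le L\delta$. Finally,

$$
\partial_t\sum_jR_j=\sum_j(\partial_t+V_j\cdot\nabla)R_j-\operatorname{div}\sum_jR_j\otimes V_j .
$$

Both sums on the right have $L^2$ norm at most $L(Na^3)^{1/2}/\nu\le L\delta$.

*Step 3: Proof of (ii).* The gradients of $u$, $\overline W_A$ and $NS^{\ell_1}*F$ are bounded. The particles with $|x-X_j|\ge r_0$ contribute at most $LNa\ell_1\le1$ to $\nabla W^{\ell_1}_A$. Therefore

$$
|\nabla\check u|\lesssim1+\sum_ja|x-X_j|^{-2}\mathbf 1_{|x-X_j|\le r_0}.
$$

The balls of radius $r_0$ overlap at most $L$ times. Hardy's inequality on each of them gives

$$
\int|g|^2|\nabla\check u|\le C\|g\|^2+La\big(\|\nabla g\|^2+r_0^{-2}\|g\|^2\big).
$$

Since $La\ll\nu$ and $La\ll r_0^2$, this is (ii).

*Step 4: Proof of (iii).* Applying (2.4) to each term of $W$ gives the identity, with

$$
\mathcal R[g]=\int(F-\sigma*F-\chi^1*\mathcal M_A)\cdot g-\nu\sum_j\int\nabla R_j:\nabla g .
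$$

The first integral is at most $L\delta\|g\|$, by (C4) and $|F-\sigma*F|\lesssim a$. For the second, we use Young's inequality, (4.4) and $\nu a\le m$. ∎

## 5 Proof of the main results

Let $e=u_N-\check u$. On $B_j$ it is the rigid motion $\eta_j+\omega_j\times(x-X_j)$. We define

$$
E=\tfrac12\|e\|^2+\tfrac m2\sum_j\big(|\eta_j|^2+\tfrac25a^2|\omega_j|^2\big),\qquad
\mathcal H(t)=\sup_{s\le t}E(s)+\nu\int_0^t\|\nabla e\|^2,
$$

$$
\mathcal N(t)=\delta+\sup_{s\le t}\|e(s)\|+\Big(\int_0^t\|\nabla e\|^2\Big)^{1/2}.
$$

Note that $\nu\mathcal N^2\lesssim\delta^2+\mathcal H$. Let $T_*\le T$ be the largest time such that

$$
\text{(4.1) holds on }[0,T_*]\qquad\text{and}\qquad\int_0^{T_*}\|\nabla e\|^2\le\lambda^4.\tag{5.1}
$$

By (1.6) and continuity, $T_*>0$. The theorems follow from two propositions.

**Proposition 5.1 (Drag law for each particle).** *For $\ell\in\{\ell_1,\ell_2\}$, all $i$ and all $t\le T_*$,*

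$$
\Big|\eta_i(t)-\int_0^t\big(u(X_i)-u(\bar X_i)-\eta_i+(\chi^\ell*e)(X_i)\big)ds\Big|\le L\Big(\delta+\frac{d\ell+\ell^{1/2}\mathcal N(t)}\nu\Big).
$$

**Proposition 5.2 (Relative energy).** *We have $\mathcal H(T_*)\le L\delta^2/\nu$.*

### 5.1 Proof of Theorem 1.1 and Theorem 1.2

Proposition 5.2 gives $\mathcal N(T_*)\le L\delta/\nu\ll\lambda^2$. We apply Proposition 5.1 with $\ell=\ell_2=\lambda$, and bound $\chi^{\ell_2}*e$ by (2.5). Since $\dot\xi_i=\eta_i$ and $u$ is Lipschitz, Gronwall's inequality yields, on $[0,T_*]$,

$$
\max_i|\zeta_i|\le L\Big(\delta+\frac{d\lambda}\nu+\frac{\lambda^{1/2}\delta}{\nu^2}+\frac{\delta}{\lambda^{1/2}\nu}\Big)\le L\theta N^{-1/2}\ll d .
$$

Both inequalities in (5.1) are therefore strict, and $T_*=T$ by continuity. Now (1.7) follows from (C1) and (4.1).

We have $\theta N^{-1/2}=N^{-8/15}\nu^{-1}$ and $\|u_N-u\|\le\|e\|+\|\check w\|\le L\delta\nu^{-1/2}$. This proves Theorem 1.2.

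By Lemma 2.1, $\|u-u^{\rm E}\|+|\Phi_t-\Phi_t^{\rm E}|\lesssim\nu$. The flow $\Phi^{\rm E}_t$ is Lipschitz, so (C6) and $h\le\nu$ give (1.8). ∎

### 5.2 Proof of Proposition 5.1

*Step 1: The test function.* Fix $i$, $\ell$ and a unit vector $b$. Let

$$
\phi^0=S^\ell(\cdot-X_i)b,\qquad\phi_j=\phi^0(X_j),\qquad\varrho=\sum_{j\ne i}\mathcal B_{X_j}(\phi^0-\phi_j),\qquad\phi=\phi^0-\varrho .
$$

Then $\phi=\phi_j$ on every $B_j$, and $\phi_i=b$. For $j\ne i$ put $k_j=a|X_{ij}|^{-2}\mathbf 1_{|X_{ij}|\le2\ell}$. By (2.3) and (2.7),

$$
|\dot\phi_j|\lesssim k_j,\qquad a^{-1}|\varrho|+|\nabla\varrho|+|\partial_t\varrho|\lesssim k_j\quad\text{for }|x-X_j|\le2a.\tag{5.2}
$$

Hence $\phi$ is supported in $\{|x-X_i|\le2\ell\}$, and

$$
|\phi|\lesssim\frac a{a+|x-X_i|},\qquad|\nabla\phi|+|\partial_t\phi|\lesssim\frac a{(a+|x-X_i|)^2}.\tag{5.3}
$$

*Step 2: The identity.* Let $w=u_N-u=e+\check w$. From (1.4) we subtract the weak form of the equation for $u$ and the relations $\dot{\bar V}_j=-A_j$:

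$$
\begin{aligned}
\Big[\int w\cdot\phi+m\sum_j\eta_j\cdot\phi_j\Big]_0^t=\int_0^t\Big\{&\int\big(w\cdot\partial_t\phi+(u_N\otimes u_N-u\otimes u):\nabla\phi\big)\\
&-\int\big(\nu\nabla w:\nabla\phi+F\cdot\phi\big)+m\sum_j\big(\eta_j\cdot\dot\phi_j+A_j\cdot\phi_j\big)\Big\}.
\end{aligned}
$$

Since $(\sigma*u_N)(X_i)=V_i=\eta_i+A_i+u(\bar X_i)$, formula (2.4) gives

$$
N\nu\int\nabla w:\nabla\phi^0=b\cdot\big(\eta_i+A_i+u(\bar X_i)-(\sigma*u)(X_i)-(\chi^\ell*w)(X_i)\big).
$$

We multiply the first identity by $N$. The two terms $b\cdot A_i$ cancel, and we find

$$
b\cdot[\eta_i]_0^t=\int_0^tb\cdot\big((\sigma*u)(X_i)-u(\bar X_i)-\eta_i+(\chi^\ell*w)(X_i)\big)+I_1+I_2+I_3+I_4,
$$

where

$$
\begin{aligned}
I_1&=-\Big[N\int w\cdot\phi+\sum_{j\ne i}\eta_j\cdot\phi_j\Big]_0^t+\int_0^t\sum_{j\ne i}\eta_j\cdot\dot\phi_j,\\
I_2&=N\int_0^t\!\!\int\big(w\cdot\partial_t\phi+(u_N\otimes u_N-u\otimes u):\nabla\phi\big),\\
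I_3&=\int_0^t\Big(\sum_{j\ne i}A_j\cdot\phi_j-N\int F\cdot\phi^0\Big),\qquad
I_4=N\int_0^t\!\!\int\big(\nu\nabla w:\nabla\varrho+F\cdot\varrho\big).
\end{aligned}
$$

We have $|\eta_i(0)|\le\delta$ and $|\sigma*u-u|\lesssim a$. Moreover, $|\chi^\ell*\check w|\le L\delta$ by Lemma 4.2(i) and (4.3). It remains to bound $I_1,\dots,I_4$.

*Step 3: Bound of $I_1$.* We have $N\|\phi\|\lesssim\ell^{1/2}/\nu$ and $\|w\|\le L\mathcal N$. By (4.1) and (4.2),

$$
\sum_{j\ne i}|\eta_j||\phi_j|\le Ld\Big(\frac{\ell^2}\nu+\frac ad\Big),\qquad\int_0^t\sum_{j\ne i}|\eta_j|k_j\le\frac{Ld\ell}\nu .
$$

Thus $|I_1|\le L\delta+L\nu^{-1}(d\ell+\ell^{1/2}\mathcal N)$.

*Step 4: Bound of $I_2$.* By Lemma 4.2(i), $|w|+|w|^2\le L(|e|+|e|^2+\delta+P)$. The weight $(a+|x-X_i|)^{-2}$, restricted to $\{|x-X_i|\le2\ell\}$, has norm $\lesssim\ell^{1/2}$ in $L^{6/5}$, norm $\lesssim\ell$ in $L^1$, and norm at most $L$ in $L^{3/2}$. So (5.3) and the inequalities of Sobolev and Hardy give

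$$
|I_2|\le\frac L\nu\int_0^t\big(\ell^{1/2}\|\nabla e\|+\|\nabla e\|^2+\ell\delta+\|P\|_{L^3}\big).
$$

By (5.1), $\int_0^t\|\nabla e\|^2\le\lambda^2\mathcal N\le\ell^{1/2}\mathcal N$. With (4.3) and $\ell\le\lambda\le\nu$, we obtain $|I_2|\le L(\delta+\ell^{1/2}\mathcal N/\nu)$.

*Step 5: Bounds of $I_3$ and $I_4$.* Since $S^\ell$ is even and symmetric, the integrand of $I_3$ is $b\cdot W^\ell_A(X_i)$ with the term $j=i$ omitted. Lemma 4.1 and (4.3) give $|I_3|\le L(\delta+d\ell/\nu)$.

For $I_4$ we use (5.2), $N\nu\lesssim1/a$, $|\nabla\check w|\lesssim1/a$ and $\sum_jk_j\le L/\nu$:

$$
|I_4|\lesssim\int_0^t\big(a^{1/2}\|\nabla e\|+a+Na^4\big)\sum_{j\ne i}k_j\le L\Big(\frac{\ell^{1/2}\mathcal N}\nu+\delta\Big).
$$

As $b$ was arbitrary, the proposition follows. ∎

### 5.3 Proof of Proposition 5.2

*Step 1: Relative energy inequality.* We expand $E$, and use (1.3) and (1.4) with $\phi=\check u$. Since $\int\check u\cdot(u_N\cdot\nabla\check u)=0$, this gives

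$$
\begin{aligned}
E(t)+\nu\int_0^t\|\nabla e\|^2\le E(0)&-\int_0^t\!\!\int e\cdot(e\cdot\nabla\check u)\\
&-\int_0^t\Big\{\int\big((\partial_t\check u+\check u\cdot\nabla\check u)\cdot e+\nu\nabla\check u:\nabla e\big)-m\sum_jA_j\cdot\eta_j\Big\}.
\end{aligned}
$$

We insert the equation for $u$ and Lemma 4.2(iii), noting that $(\sigma*e)(X_j)=\eta_j$. The drag terms cancel, and the expression in braces equals

$$
\int\partial_t\check w\cdot e-\int(\check u\otimes\check u-u\otimes u):\nabla e+\mathcal R[e]-D[e].
$$

By (1.6) and Lemma 4.2(i), $E(0)\le L\delta^2$. Since $\dot\xi_j=\eta_j$, we also have $m\sum_j|\xi_j|^2\lesssim\delta^2+\mathcal H$. Lemma 4.2, (4.3) and Young's inequality now yield

$$
E(t)+\frac\nu2\int_0^t\|\nabla e\|^2\le C\int_0^t\mathcal H+\frac{L\delta^2}\nu+\int_0^t|D[e]|.\tag{5.4}
$$

*Step 2: The displacements are a linear response.* Let $\tilde e=\chi^{\ell_1}*e$, and define

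$$
\Xi(t,z)=\int_0^t\nabla_v\Phi_{t,s}(\Phi_sz)\,\tilde e(s,\mathsf X_sz)\,ds .
$$

By Duhamel's formula, $\Xi=(\Xi^x,\Xi^v)$ solves

$$
\dot\Xi^x=\Xi^v,\qquad\dot\Xi^v=\nabla u(t,\mathsf X_tz)\,\Xi^x-\Xi^v+\tilde e(t,\mathsf X_tz),\qquad\Xi(0)=0 .
$$

By Proposition 5.1 with $\ell=\ell_1$, the deviation $\zeta_j$ solves the integrated form of the same system for $z=z_j$, up to an error $L(\delta+\lambda^2\mathcal N/\nu)$. Here we used (2.1), (2.5) and

$$
|u(X_j)-u(\bar X_j)-\nabla u(\bar X_j)\xi_j|\lesssim d^2\le\delta,\qquad
|\tilde e(X_j)-\tilde e(\bar X_j)|\lesssim d\ell_1^{-3/2}\|\nabla e\|\le\lambda^9\|\nabla e\| .
$$

Since $\lambda^2/\nu=\theta^2\nu$, Gronwall's inequality gives

$$
\max_j|\zeta_j(t)-\Xi(t,z_j)|\le L\big(\delta+\theta^2\nu\mathcal N(t)\big).\tag{5.5}
$$

*Step 3: Reduction to a bilinear form.* We expand $D[e]$ to first order in the $\xi_j$. By (2.5), the remainder is $\lesssim d^2\ell_1^{-5/2}\|\nabla e\|\le\delta\|\nabla e\|$.

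By (C2), the function $m\sum_j|\chi^{\ell_1}(\bar X_j-\cdot)|$ is at most $L$, and it has bounded support. Hence $m\sum_j|\nabla\tilde e(\bar X_j)|\le L\|\nabla e\|$. Replacing $\xi_j$ by $\Xi^x(t,z_j)$ and using (5.5), we find

$$
\Big|D[e(t)]-\int_0^tm\sum_jQ_{t,s}(z_j)[e(t),e(s)]\,ds\Big|\le L\big(\delta+\theta^2\nu\mathcal N(t)\big)\|\nabla e(t)\|.\tag{5.6}
$$

Replacing the sum over $j$ by the integral against $f_{\rm in}$ costs at most $\int_0^tq(t,s)\|\nabla e(t)\|\|\nabla e(s)\|\,ds$. By (C5), the time integral of this error is $\lesssim\lambda^3\mathcal N^2\le\theta^2\nu\mathcal N^2$.

*Step 4: Integration by parts in the velocity.* We take the phase space position $z=(x,v)$ at time $s$ as the variable of integration. The chain rule gives

$$
\int Q_{t,s}[g,g']f_{\rm in}=\int f(s,z)\,A(t,\Phi_{t,s}z)\cdot\big(\tilde g'(x)\cdot\nabla_v\big)\big[\tilde g(\mathsf X_{t,s}z)\big]\,dz .
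$$

Since $\tilde g'(x)$ does not depend on $v$, this equals

$$
-\int\tilde g(\mathsf X_{t,s}z)\cdot\big(\tilde g'(x)\cdot\nabla_v\big)\big[f(s,z)A(t,\Phi_{t,s}z)\big]\,dz .
$$

The last bracket is bounded in $C^1$ and supported in a fixed ball, and $\Phi_{t,s}$ has Jacobian $e^{-3(t-s)}$. By the Cauchy–Schwarz inequality and (2.5),

$$
\Big|\int Q_{t,s}[g,g']f_{\rm in}\Big|\le C\|g\|\,\|g'\|.\tag{5.7}
$$

No derivative of $g$ remains, and the constant contains neither $\nu$ nor a logarithm.

*Step 5: Conclusion.* Steps 3 and 4 show that

$$
\int_0^t|D[e]|\le C\int_0^t\mathcal H+L\delta\mathcal N(t)+L\theta^2\nu\mathcal N(t)^2\le C\int_0^t\mathcal H+\frac{L\delta^2}\nu+\frac18\mathcal H(t).
$$

In the second inequality we used Young's inequality, $\nu\mathcal N^2\lesssim\delta^2+\mathcal H$ and $L\theta^2\to0$. We insert this in (5.4). The resulting right-hand side is nondecreasing in $t$, so $\mathcal H(t)$ is at most three times this right-hand side. Absorbing $\frac38\mathcal H(t)$, we obtain

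$$
\mathcal H(t)\le C\int_0^t\mathcal H+\frac{L\delta^2}\nu\qquad\text{for }t\le T_*.
$$

Gronwall's inequality completes the proof. ∎
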